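\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Cs}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

\begin{document}

\title[A Siegel domain in dimension three]{A uniformly quasiregular map of the three-sphere with a Siegel domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

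\begin{abstract}
For every irrational $\alpha$ of bounded type, we construct a non-injective uniformly quasiregular map of $\Sph^3$ that rotates a solid torus through the angle $2\pi\alpha$ about its core circle. The solid torus is a Fatou component, and its core consists of Siegel fixed points. To our knowledge, this is the first Siegel domain in a dimension greater than two. We start from a quasiregular map that sends most points into the solid torus, so that the remaining orbits must pass through thin walls. Nash--Kuiper corrugation along these walls then takes the place of the measurable Riemann mapping theorem.
\end{abstract}

\maketitle

\section{Introduction}

A non-injective map $f\colon\Sph^n\to\Sph^n$ is \emph{uniformly quasiregular} (uqr) if its iterates are quasiregular with a common bound on the dilatation. As for rational maps, the sphere splits into a Fatou set $\F(f)$ and a Julia set $\J(f)$. Hinkkanen, Martin and Mayer \cite[Proposition~4.9]{HMM} showed that an invariant Fatou component is an attracting or superattracting basin, a parabolic basin, or a \emph{rotation domain}, on which $f$ is a homeomorphism whose iterates accumulate at the identity. A rotation domain containing a fixed point is a \emph{Siegel domain}, and the point is a \emph{Siegel fixed point}.

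In the plane, Siegel domains exist by Siegel's theorem \cite{Si}. For $n\ge3$ their possible structure was studied in \cite{Ma,HM}, and rotation domains remain an alternative in the recent Denjoy--Wolff theorem of \cite{Fl}. But the published examples known to us are of other kinds:
\begin{itemize}
\item Latt\`es-type maps have empty Fatou set, and power maps have superattracting basins \cite{May};
\item conformal traps give an attracting basin \cite{IM}, or a parabolic one \cite{HMM};
\item Fletcher and Martin \cite{FM} construct a map with infinitely many Fatou components, all of which fall into one superattracting basin; see also Martin and Peltonen \cite{MP} for maps with infinitely many components.
\end{itemize}
It is also proved in \cite{FM} that a uqr map which expands uniformly near its Julia set has no rotation domains. We show that without this hypothesis even Siegel domains occur.

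Regard $\Sph^3$ as the unit sphere in $\C^2$, and put
\[
R(z,w)=(z,e^{2\pi i\alpha}w),\qquad U=\{|w|<|z|\}.
\]
Recall that $\alpha$ is of \emph{bounded type} if $\inf_{t\ge1}t\dist(t\alpha,\Z)>0$, where $t$ runs over the integers.

\begin{theorem}\label{thm:main}
Let $\alpha$ be an irrational number of bounded type. There is a uqr map $f\colon\Sph^3\to\Sph^3$ such that $U$ is a component of $\F(f)$ and $f=R$ on $\overline U$. Moreover:
\begin{itemize}
\item every point of the circle $\{w=0\}$ is a Siegel fixed point;
\item the torus $\partial U$ lies in $\J(f)$, and each of the $R$-invariant circles that foliate it contains a branch point of $f$.
\end{itemize}
\end{theorem}

So all three cases of the classification occur in dimension three. The branch points on $\partial U$ are recurrent, like the critical point on the boundary of a quadratic Siegel disc of bounded type.

In the plane, such a disc can be obtained by the surgery of Douady and Ghys \cite{Do}, which ends by integrating an invariant conformal structure. In space this last step is not available. The usual substitute is to make the map M\"obius near its Julia set, but that is impossible here. A map that is M\"obius near $\partial U$ and equals $R$ on $U$ equals $R$ on both sides of $\partial U$, and then $\partial U\subset\F(f)$. We therefore allow distortion on the Julia set and remove it afterwards, using $U$ itself as a trap in the sense of \cite{IM}. There are four ingredients.
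\begin{enumerate}
\item A way of reducing the dilatation of a quasiconformal map to a fixed constant near a surface (Section~\ref{sec:thin}). It combines the corrugations of Nash and Kuiper \cite{Na,Ku} with Sullivan's deformation theory \cite{Su,TV}.
\item A tree-like chamber outside $U$ that meets every orbit of $R$ there, and whose ends form a Cantor set in $\partial U$ (Section~\ref{sec:tree}).
\item A quasiregular map that is the identity outside the chamber and sends all of it, except for a thin layer along its wall, into $U$ (Section~\ref{sec:wall}). The local model is a map equal to the identity in a half-space, of the kind first built by Nicks and Sixsmith \cite{NS}. To keep the degree finite we must insert tubes of very large dilatation. As in \cite{FM}, the cover is completed abstractly and then transferred to the sphere.
\item A perturbation which keeps the orbit of the branch set away from the branch set, outside $\overline U$ (Section~\ref{sec:branch}). The idea goes back to the invariant cell structures of Farrell and Jones \cite{FJ}.
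\end{enumerate}
In Section~\ref{sec:uqr} we remove the distortion of the layer by (i), and that of the tubes by a squeezing operation whose cost does not depend on the size of that distortion. Section~\ref{sec:dyn} passes to the limit.

\section{Conformal structures and thin sets}\label{sec:thin}

A \emph{conformal structure} is a measurable Riemannian metric, up to a positive factor. For two such structures, $K(\mu,\nu)$ is the ratio of the largest to the smallest $\nu$-length of a $\mu$-unit vector. This function is symmetric and submultiplicative, and bounds on it are understood almost everywhere. The standard structure is $e$. We measure the dilatation of a map $u$ by $K(e,u^*e)$, which controls, and is controlled by, the maximal dilatation. A structure $\nu$ is \emph{$K$-standard} on an open set if there is a quasiconformal embedding $\tau$ of that set in $\R^3$ with $K(\nu,\tau^*e)\le K$.

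A \emph{$K$-quasisimilarity} is a map that is $K$-bi-Lipschitz after rescaling. We write $B_t$ for the ball of radius $t$ about $0$ in $\R^3$, and $N_t(A)$ for the $t$-neighbourhood of $A$. A constant is \emph{absolute} if it depends at most on $\alpha$. The letter $L$ denotes a large absolute constant that may change from line to line.

We use two known results.

\begin{theorem}[Sullivan; Tukia and V\"ais\"al\"a {\cite[\S3]{TV}}]\label{thm:def}
Let $G\subset\R^3$ be open, $A\subset G$ compact, $A'$ closed, and $\varepsilon>0$. A quasiconformal embedding $u$ of $G$ that is close enough to the inclusion can be changed by less than $\varepsilon$, on a compact subset of $G$, into a quasiconformal embedding that is the identity on $A$. The closeness required does not depend on the dilatation of $u$, and the new dilatation is bounded in terms of the old. If $u=\id$ on $G\cap N_\varepsilon(A')$, the new map is the identity on $G\cap A'$. The same holds for locally bi-Lipschitz embeddings.
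\end{theorem}

The bound on the new dilatation can be taken independent of the sets. Indeed, one can treat the cubes of a fine grid in a bounded number of rounds, and only finitely many configurations then occur.

\begin{theorem}[Moise, Munkres \cite{Mo,Mu}; Kiikka \cite{Ki}]\label{thm:smooth}
An embedding of an open subset of $\R^3$ in $\R^3$ can be approximated, within any positive continuous error function, by a smooth embedding. If it is already a smooth embedding near a closed set, it can be left unchanged there. A $K$-quasiconformal embedding has smooth approximations whose dilatation is bounded in terms of $K$.
\end{theorem}

Let $\Delta$ be the closed unit disc in the plane $\{x_3=0\}$.

\begin{lemma}\label{lem:local}
For every $K_1$ there is $K_2$, and for all $K_1$, $K$ and $\varepsilon>0$ there are $K'$ and $\rho>0$, with the following property. Let $u\colon B_4\to\R^3$ be a $K$-quasiconformal embedding that is $K_1$-quasiconformal on $B_4\cap N_\varepsilon(A)$ for some set $A$. Then there is a $K'$-quasiconformal embedding that equals $u$ outside $B_3$ and is $K_2$-quasiconformal on $B_4\cap N_\rho(A\cup\Delta)$.
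\end{lemma}

\begin{proof}
Call a bound \emph{good} if it depends only on $K_1$. Let $(u_i,A_i)$ be a sequence of data with the same $K_1,K,\varepsilon$. After normalising and passing to a subsequence, $u_i$ converges to an embedding $u$, and $A_i\cap B_{4+\varepsilon}$ converges to a compact set $A$. It suffices to find a good $K_2$, and some $K'$ and $\rho$, that serve for all large $i$.

\emph{Step 1: smoothing.} Apply Theorem~\ref{thm:smooth} on $N_\varepsilon(A)$, and then relative to a slightly smaller set. This gives smooth embeddings $\gamma$, as close to $u$ as we wish, with good dilatation on $N_{3\varepsilon/4}(A)$.

\emph{Step 2: corrugation.} Let $\vartheta$ be a cut-off function on the plane, equal to $1$ on $\Delta\setminus N_{\varepsilon/2}(A)$ and supported in $B_2\setminus N_{\varepsilon/3}(A)$. Consider the metric
\begin{equation}\label{eq:nash}
\gamma^*e+\lambda\vartheta^2(dx_1^2+dx_2^2)
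\end{equation}
on the plane. Its eccentricity is nowhere larger than that of $\gamma^*e$, and for large $\lambda$ it is at most $2$ where $\vartheta=1$. So it is good on $\Delta$.

Let $v$ be the vector field on the plane with $dx_1(v)=1$ that is $\gamma^*e$-orthogonal to $\ker dx_1$, let $|v|$ be its length in this metric, and let $\mathbf n$ be the unit normal to the image of the plane. Parametrising a sine curve of suitable amplitude with constant speed, we get functions $\Gamma_1(x,t)$ and $\Gamma_2(x,t)$, periodic in $t$ and zero where $\vartheta=0$, with
\[
\dot\Gamma_1>-1,\qquad (1+\dot\Gamma_1)^2|v|^2+\dot\Gamma_2^2=|v|^2+\lambda\vartheta^2.
\]
Put $x'=x+k^{-1}\Gamma_1(x,kx_1)v$. The metric induced by $x\mapsto\gamma(x')+k^{-1}\Gamma_2(x,kx_1)\mathbf n(x')$ tends to $\gamma^*e+\lambda\vartheta^2dx_1^2$ as $k\to\infty$. This map is a reparametrisation followed by a normal graph, so it extends to a $C^0$-small change of $\gamma$ near the support of $\vartheta$. Repeating with $x_2$ approximates \eqref{eq:nash}.

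Finally, by uniqueness of tubular neighbourhoods, a further $C^0$-small change makes $\partial_3\gamma$ normal and of length $|\partial_1\gamma|$ on the support of $\vartheta$. Just outside the support we interpolate linearly with the old $\partial_3\gamma$. Now $\gamma$ has good dilatation near $\Delta$ and on $N_{\varepsilon/4}(A)$.

\emph{Step 3: gluing.} Fix such a $\gamma$ close to $u$. For large $i$, the map $\gamma^{-1}\circ u_i$ is close to the inclusion on $B_3$, and has good dilatation on $G=B_3\cap N_{\varepsilon/5}(A)$. By Theorem~\ref{thm:def} in $G$, we make it the identity on $B_{5/2}\cap N_{\varepsilon/8}(A)$, keeping good dilatation in $G$. By the same theorem in $B_2$, we then make it the identity on $B_{3/2}$, keeping it the identity on $B_2\cap N_{\varepsilon/16}(A)$. Composing with $\gamma$ gives the required map. The constants $K'$ and $\rho$ depend on $\gamma$ but not on $i$.
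\end{proof}

Let $X$ be a $3$-manifold with a length metric $\sigma$, and let $Z\subset X$ be closed. We call $(X,Z)$ \emph{regular} if each unit ball centred on $Z$ lies in an $L$-bi-Lipschitz image of a Euclidean ball, in which $Z$ is covered by $L$ images of planes under $L$-bi-Lipschitz homeomorphisms of $\R^3$. Working \emph{at scale $\lambda$} means replacing $\sigma$ by $\sigma/\lambda$. Regularity passes to smaller scales.

\begin{proposition}\label{prop:thin}
Let $(X,Z)$ be regular. Suppose that on each unit ball centred on $Z$, the structure $\nu$ is $L'$-standard and $K(\sigma,\nu)\le K$. Then there is a quasiconformal homeomorphism $\psi$, supported in $N_1(Z)$ and moving points by less than $1$, such that
\[
K(\sigma,\psi^*\nu)\le\Phi(K,L')\ \text{ on }N_1(Z),\qquad K(\sigma,\psi^*\nu)\le K_0(L')\ \text{ on }N_\rho(Z),
\]
where $\rho=\rho(K,L')>0$. The estimates are local: at a point $x$, one may use any values of $K$ and $L'$ that are valid within distance $2$ of $x$.
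\end{proposition}

The point is that $K_0$ does not depend on $K$. We take $\Phi$ increasing, with $\Phi(K,L')\ge K$.

\begin{proof}
Cover $Z$ by discs $\zeta(\Delta)$, where the maps $\zeta\colon B_4\to X$ are $L$-quasisimilarities of one small ratio. We can divide them into an absolute number of classes, independent of the ratio, so that within each class the images are disjoint. Treat the classes in turn. For each $\zeta$, apply Lemma~\ref{lem:local} to $u=\tau\circ\zeta$, where $\tau$ is a standard chart for the current pull-back of $\nu$, and $A$ is the preimage of the discs already treated. Use the least integer constants that are valid for this $\zeta$, and the largest width $\varepsilon$ guaranteed by the earlier steps that meet it. If $u'$ is the result, pull back by $\zeta\circ u^{-1}\circ u'\circ\zeta^{-1}$.

The bound near the treated discs grows only through $K_1\mapsto K_2$ and changes of chart, so it never involves $K$. If the ratio is small, the total displacement and the total range of dependence are less than $1/2$.
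\end{proof}

\section{The tree and the chamber}\label{sec:tree}

Put $H=\Sph^3\setminus\overline U$. Give $\Sph^3$ an $R$-invariant Riemannian metric in which a neighbourhood of $\partial U$ is the flat product $(\R^2/\Z^2)\times(-1,1)$, with $x_3>0$ in $H$ and $R(x)=x+(\alpha,0,0)$. From now on $e$ refers to this metric on $\Sph^3$. Extend $x_3$ from a neighbourhood of $\partial U$ to a smooth positive $R$-invariant function $\hgt$ on $H$, the \emph{height}. Let $d$ be the metric $|dx|/\hgt(x)$ on $H$. Then $R$ is an isometry of $d$.

Since $\alpha$ is of bounded type, any $T$ consecutive multiples of $\alpha$ are $1/(LT)$-separated and $L/T$-dense in $\R/\Z$. This is the only property of $\alpha$ that we use.

The construction has four large integer parameters, chosen in the order
\[
b=q^2,\qquad s,\qquad m,\qquad\beta.
\]

\subsection*{The tree}
Let $\ell_j=10^{-6}b^{-j}$. A \emph{node} $v$ of generation $j$ consists of a point $p_v\in\partial U$, the ball $Q_v=B(p_v,10\ell_j)$, and a \emph{row}, namely the interval of length $\ell_j$ centred at $x_2(p_v)$. Choose nodes of generation $0$ whose rows tile $\R/\Z$ and for which the concentric balls $10Q_v$ are disjoint.

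A \emph{brood} of $v$ consists of $b$ children whose rows tile that of $v$, in order. The $k$-th child has first coordinate
\[
x_1(p_v)+\big(q\,(k\bmod q)+e_k\big)\ell_{j+1},\qquad e_k\in\{0,\dots,10^6\}.
\]
The nodes of generation $0$ and their descendants through successive broods are the \emph{main} nodes. When $\beta$ divides $j$, each main node of generation $j$ has a second brood, shifted by $2\ell_j$ in the $x_1$-direction. These children and their descendants are \emph{side} nodes, and they stop after $2\beta$ generations. A side node in the last $\beta$ of these generations is \emph{old}.

Thus each row carries at most three nodes. For $j>\beta$, exactly one of them is old. Distinct nodes of generation $j\ge1$ are at least $q\ell_j/2$ apart. We choose the $e_k$ so that, for nodes $v,v'$ of generation $j$ and a small absolute $c_1$,
\begin{equation}\label{eq:pack}
|R^t(p_v)-p_{v'}|\ge100\ell_j\qquad\text{whenever }0<|t|\le c_1/\ell_j.
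\end{equation}
To do so, place the nodes of a generation one at a time. At most $603$ nodes $v'$ lie in rows close enough to matter. If $c_1$ is small, the points $R^{-t}(p_{v'})$ are more than $10^7\ell_j$ apart, so each $v'$ excludes at most $201$ values of $e_k$. The case $v=v'$ is automatic, and the case $j=0$ is vacuous.

The nested balls of the main nodes define a Cantor set $\Cs\subset\partial U$ of finite length. It meets every circle $\{x_2=\text{const}\}$. An old node of generation $j$ is at distance at least $\ell_{j-\beta}$ from $\Cs$.

\subsection*{Shields}
Put $T_i=c_1/(4b\ell_i)$, and fix a large $i_0>\beta+2$. Let $u$ be a node of generation $i\ge i_0$. Its \emph{host} is the old node $o$ of generation $i-2$ whose row contains that of $u$. Since $L/T_i<\ell_{i-2}/10$ for large $b$, there is an integer $t(u)\in[T_i,2T_i]$ for which $R^{-t(u)}(p_u)$ has first coordinate within $\ell_{i-2}/10$ of $x_1(p_o)-3\ell_{i-2}$.

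The \emph{shield} $D(u)$ is the box over the square of side $40\ell_i$ centred at the point of $\ell_i\Z^2$ nearest to $R^{-t(u)}(p_u)$, between the heights $\eta\ell_{i+s+1}$ and $\ell_i$. Here $\eta$ is a small absolute constant, fixed in Lemma~\ref{lem:blobs}. The lower face is the \emph{floor}. By \eqref{eq:pack}, the shields are disjoint.

Let $j_0=i_0+s$. For a node $v$ of generation $j\ge j_0$, whose ancestor of generation $j-s$ is $u$, write $t_v=t(u)$ and $D_v=D(u)$. Let $t_v^-$ be the corresponding time for the parent of $v$, with $t_v^-=0$ if $j=j_0$. Then $t_v^-<t_v$, and
\begin{equation}\label{eq:shield}
R^{-t_v}\big(2Q_v\cap\{\hgt\ge\ell_{j+1}\}\big)\subset D_v.
\end{equation}

\subsection*{The chamber}
In coordinates centred at $p_v$, the \emph{body} of a node $v$ of generation $j$ is
\[
\Omega_v=\big([4\ell_j,5\ell_j]\times[-\ell_j,\ell_j]\times[3\ell_{j+1},4\ell_j]\big)\cup\big([-\ell_j,5\ell_j]\times[-\ell_j,\ell_j]\times[3\ell_{j+1},4\ell_{j+1}]\big).
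\]
It lies in $Q_v$ and meets the bodies of the children of $v$. Join each shield $D(u)$ to the body of its host $o$ by a \emph{stem}, a union of Whitney cubes in $Q_o$ at heights at least $\ell_i/2$, away from the balls of the children of $o$. Join the bodies of generation $0$ by a \emph{top} at heights at least $\ell_0$, whose interior meets every invariant circle of height at least $3\ell_0$. We make these attachments in the pattern of a tree, and round the edges. The result is the \emph{chamber} $\Omega$, a closed subset of $H$ with closure $\Omega\cup\Cs$.

Its \emph{wall} $\Sigma=\partial\Omega\cap H$ is a smooth connected surface with absolutely bounded geometry in the metric $d$. Up to similarity, only finitely many configurations occur near a node, and the list does not depend on $\beta$. We say that a construction has \emph{finite type} if, in the same sense, it uses only finitely many local models.

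\begin{lemma}\label{lem:visits}
There is $N=N(b,s)$ such that the following holds for large $m$. Let $y_0,\dots,y_k\in H\setminus\Omega$. Suppose that $d(y_{i+1},R(y_i))\le L/m$, and that $y_{i+1}=R(y_i)$ when $d(y_i,\Omega)>1/4$. Then at most $N$ of the $y_i$ satisfy $d(y_i,\Omega)\le1/2$. In particular $d(y_k,R^k(y_0))\le NL/m$.
\end{lemma}

\begin{proof}
Each invariant circle in $H$ passes through the centre of a $d$-ball of radius $1/L$ contained in $\Omega$. It meets $N_1(\Omega)$ in a set covered by boundedly many arcs of unit $d$-length, because only $s+L$ generations reach its height, each with boundedly many nodes in nearby rows. By the density and separation of orbit segments, the $R$-orbit of $y_0$ reaches the middle half of that ball after fewer than $N$ visits to $N_1(\Omega)$. Until then the $y_i$ follow this orbit to within $NL/m$. So the sequence must end before that time.
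\end{proof}

A \emph{zone} of generation $j\ge j_0$ is a ball $R^{-t}(2Q_v)$, where $v$ has generation $j$ and $t_v^-<t\le t_v$.

\begin{lemma}\label{lem:zones}
In the flat metric:
\begin{enumerate}
\item a zone $R^{-t}(2Q_v)$ of generation $j$ is at distance at least $q\ell_j/4$ from $\Sigma\cup\Cs$, apart from the floor of $D_v$ when $t=t_v$;
\item distinct zones of generations $j$ and $j'$, with $j\le j'\le j+s/2$, are at distance at least $q\ell_j/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $i=j-s$. By \eqref{eq:pack}, the zone is at distance at least $50\ell_i$ from all the balls of generation $i$. Outside these balls, $\Omega$ lies at heights at least $\eta\ell_{j-1}$, except for shields $D(u')$ with $u'$ of generation $i'\in\{i-1,i,i+1\}$. For such a shield, $|t-t(u')|\le c_1/\ell_{i'}$. So it is at distance at least $50\ell_{i'}$ from the zone, unless $t=t(u')$ and $u'$ is an ancestor of $v$. As $t_v^-<t\le t_v$, this forces $D(u')=D_v$. The faces of $D_v$ other than its floor are at distance at least $\ell_i/2$.

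(ii) If the two times are equal, neither node descends from the other, so they lie in different balls of generation $j$. Otherwise apply \eqref{eq:pack} to their ancestors of generation $j'-s$.
\end{proof}

\section{The wall and the tubes}\label{sec:wall}

Identify $\Sph^3$ with $\R^3\cup\{\infty\}$ by a fixed diffeomorphism that maps $\overline H$ to a compact subset of $\{x_3\ge0\}$, and is a horizontal translation on each ball $10Q_v$ of generation $0$. The lower half-space then lies in $U$. Write $\bar x=(x_1,x_2,-x_3)$.

Let $m$ be even, and put
\[
\delta=m^{-3m},\qquad r_*=m^3\delta,\qquad r=m^4\delta.
\]
Let $E(t)$ be the closed $t$-neighbourhood of $\Sigma$ in the metric $d$. The \emph{layer} is $E=E(m^2\delta)$. Let $I$ be the part of $E$ in the bodies of generation at least $j_0$. Write $A_a=\diag(1,1,a)$.

\begin{proposition}\label{prop:model}
If $m$ is large, and $\beta$ is large in terms of $m$, there is a quasiregular map $\phi\colon\Sph^3\to\Sph^3$ equal to the identity outside $\Omega$, and a set $S\subset E\cap\Omega$ with a length metric $\sigma$, such that:
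\begin{enumerate}
\item $\phi(\Omega\setminus S)\subset U\cup\Cs$;
\item with $Z=\Omega\cap\phi^{-1}(\partial U\setminus\Cs)$, the pair $(S,Z)$ is regular at an absolute scale;
\item outside a family of disjoint \emph{stretched tubes} contained in $I$, we have $K(\sigma,e)\le L$ and $\sigma\ge d/(L\delta)$;
\item each stretched tube is the middle third of a tube with an $L$-bi-Lipschitz chart $\tau$, for the metric $\sigma$, onto $\D\times[0,3]$, and on the middle third $K(e,(A_a\circ\tau)^*e)\le L$ for some $a\in[1,a_*]$.
\end{enumerate}
\end{proposition}

We have no control of the constant $a_*<\infty$. Some further details of the construction are used later. The proof needs two results on $3$-manifolds.

\begin{theorem}[Berstein and Edmonds {\cite[\S6]{BE}}]\label{thm:BE}
Let $W$ be a compact connected oriented PL $3$-manifold with connected boundary. Every sense-preserving PL branched cover $\partial W\to\partial B_1$ of degree at least $3$ extends to a PL branched cover $W\to\overline{B_1}$.
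\end{theorem}

This form follows from the case of two boundary components in \cite[Theorem~3.1]{PRW}, by removing a ball and coning.

\begin{theorem}[{\cite[\S4]{TV}}]\label{thm:TV}
A homeomorphism between Lipschitz $3$-manifolds that is locally bi-Lipschitz near a closed set can be approximated by a locally bi-Lipschitz homeomorphism that agrees with it near that set.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
All choices below are made of finite type.

\emph{Step 1: a flat wall.} For $t\ge0$, put $\theta=\min\{t,1\}$ and $T=\theta e^t$. Let $c(\cdot,t)$ be the odd piecewise linear function with $c(x+4,t)=c(x,t)+4$, breaks at $2\pm\theta$ modulo $4$, and $c(2\mp\theta,t)=2\pm T$. The map
\[
(x_1,x_2,t)\mapsto\big(c(x_1,t),\,c(x_2,t),\,T\big)
\]
has all its singular values comparable to $e^t$. It reverses orientation exactly on the beam $\{|x_1-2|\le\theta,\ |x_2|\le2-\theta\}$ and on the beams obtained from it by translations in $4\Z^2$ and by exchanging $x_1$ and $x_2$. It maps this beam homeomorphically onto the region above the graph of $\max\{|y_1-2|,|y_2|-2\}$. On each such beam, follow the map by vertical reflection in the corresponding graph. This is Alexander's device \cite{Al}.

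The result $\Psi$ is sense-preserving and is the identity for $t=0$. It commutes with the exchange of $x_1$ and $x_2$ and with reflection in the planes $\{x_i\in2\Z\}$, $i=1,2$. Moreover $|\Psi-\id|\le Le^t$, and $|\Psi-\id|\ge e^t/L$ for $t\ge L$. The breaks and the planes $\{t\in\Z\}$ cut the half-space into convex \emph{cells}. On each cell, $\Psi$ agrees with an $L$-quasisimilarity of $\R^3$.

\emph{Step 2: the collar.} Divide $\Sigma$ into smooth quadrilaterals of absolutely bounded geometry. For each of them, let $\pi(\xi_1,\xi_2,t)$, with $\xi_1,\xi_2\in[0,1]$, be normal coordinates, where $t$ is the $d$-depth in $\Omega$. We take the parametrisations to match along common sides. For $x=\pi(\xi)$, put
\[
V(x)=D\pi(\xi)\big(\delta\Psi(\xi/\delta)-\xi\big),\qquad
\phi_0(x)=x+\big(V(x)^*+(\bar x-x)^*\big)^*,
\]
where $v^*=v/|v|^2$. By the symmetries of $\Psi$, the field $V$ is tangent to the faces between adjacent prisms, and the two definitions agree there. For fixed $x$, the point $\phi_0(x)$ is a M\"obius function of $V$. It equals $x+V$ to first order at $V=0$, and tends to $\bar x$ as $V\to\infty$.

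We use this formula on the \emph{collar}, which extends from $\Sigma$ until $|V|/\hgt$ has reached a large absolute constant. Its depth is $O(\delta\log(1/\delta))=o(m^2\delta)$, and its inner boundary is mapped near $\bar x$. The derivatives of $D\pi$, and of the M\"obius map with respect to $x$, contribute a relative error $O(\delta)$. So on each cell $\phi_0$ is still a sense-preserving $L$-quasisimilarity that extends to $\R^3$, with an inversion of the target understood near poles. The branch set lies in the edges of the cells, and the local index is at most $L$.

Near points mapped close to $\Cs\cup\{\infty\}$, we post-compose locally with small diffeomorphisms, so that the images of the edges avoid this set. On the scale of the cells, the clearance from $\infty$ can be made absolute. The clearance from $\Cs$ can be made to depend only on $b$, because the part of $\Cs$ in a ball is covered by $O(1/\varepsilon)$ balls of relative radius $\varepsilon$, and $1+1<3$.

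For the same reason, each column of cells with no break in its interior and on which both slopes of $c$ are positive contains a line $\{(\xi_1,\xi_2)=\text{const}\}$ that stays at distance $c(b)\delta$ from the edges and from $\phi_0^{-1}(\Cs\cup\{\infty\})$. Choose one in each such column, and call these the \emph{normal lines}. They are $L\delta$-dense along $\Sigma$. Lastly, by the bi-Lipschitz annulus theorem \cite[\S5]{TV}, we make $\phi_0$ M\"obius on disjoint balls that cover $\phi_0^{-1}(\Cs\cup\{\infty\})$ and avoid the edges and normal lines. The balls about the poles have $d$-radius at least $\delta/L$.

\emph{Step 3: ropes.} The cone $\Gamma=\{y_3\ge-|y|/2\}$, with the metric $|dy|/|y|$, is bi-Lipschitz to $\overline\D\times\R$. Fix an embedding of a short shell $\Gamma\cap\{c\le|y|\le1\}$ in $\overline{B_1}$ that is the identity near $\partial B_1$ and ends as a thin round tube running down the negative axis. We call this embedding, and its M\"obius conjugates, a \emph{turn}. A turn lets us continue a M\"obius inverse branch of $\phi_0$, restricted to a translate of $\Gamma$, as a thin round tube.

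This tube can be led out of the collar. It follows the lift of a path in the lower half-space that starts vertically and ends at $\bar x$. It can then run along $\Sigma$ in the part of $E$ beyond the collar. By general position, all such tubes can be kept disjoint from each other, from the normal lines, and from the set $S$ defined below, apart from their own ends. A thin enough round tube of slowly varying radius is $L$-quasiconformal to a straight cylinder.

Let $a$ be a pole lying in a shield or a stem, and let $\Gamma_a$ be the translate of $\Gamma$ with vertex in $\partial U$ below $a$. Remove a ball about $a$, of radius comparable to $\delta$, and continue the inverse branch along such a tube, without stretching. This \emph{rope} covers a long shell in $\Gamma_a$. It leads to the body of the host, where it ends, by another turn, in a tiny M\"obius ball covering the rest of the neighbourhood of $\infty$. We make all ropes of conformal length at least $m$.

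Their conformal lengths are bounded independently of $\beta$. Since hosts are old, for large $\beta$ the image of each rope lies within a small fraction of $\dist(a,\Cs)$ from $a$. This fixes $\beta$. All the M\"obius balls now lie in the bodies or in the top, and all but finitely many lie in $I$.

\emph{Step 4: stretched tubes.} The map still has infinite degree. For each pole, remove the M\"obius preimage of the exterior of $Q_v$, where $v$ is a main ancestor, at a bounded distance in the tree, that is high enough for this to be possible and for the pole to lie in $\frac12Q_v$. About each remaining preimage of a point of $\Cs$, remove a M\"obius preimage of $3Q_w$, where $w$ is a main node at a bounded distance. We leave finitely many M\"obius balls uncut, so that every hole lies in the same component of $I$ as the body of its node.

For a main node $v$ of generation at least $j_0$, let $P_v$ be $Q_v$ minus the balls $3Q_w$ of its main children. The number $n_v$ of remaining preimages of a point of $P_v\cap\partial U$, counted with index, does not depend on the point, and it is bounded. Choose $n_*\ge3+\sup n_v$. Place $n_*-n_v$ tiny similar copies of $P_v$ in $I\cap\Omega_v$, beyond the collar, and map them onto $P_v$. In generation $j_0$, use instead tiny M\"obius copies of the whole complement of the balls $3Q_w$.

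For each main node $w$ of generation greater than $j_0$, there are now as many free boundary spheres over $\partial(3Q_w)$ as over $\partial Q_w$. Pair them. Join each pair by a tube in $I$ that covers $(p_w+\Gamma)\cap(3Q_w\setminus Q_w)$. Its first and last thirds are turns. Its middle third is a long thin round tube, on which the inverse map is stretched lengthwise by whatever factor $a\ge1$ is needed. By finite type, $a\le a_*$.

We still write $\phi_0$ for the map on all these pieces. For $y=\phi_0(x)$, put
\begin{equation}\label{eq:kappa}
\kappa(x)=\min\{\delta\hgt(a)+|y-a|,\ \dist(y,\Cs)\},\qquad\sigma=\phi_0^*|dy|/\kappa.
\end{equation}
Here the \emph{base point} $a$ is $x$ itself on the collar, and is the original pole on a rope and its terminal ball. On the pieces added in this step, $\kappa=\dist(y,\Cs)$. These definitions are comparable where the pieces meet. Let $S$ consist of the ropes, the tubes, and the points of the other pieces with $y\notin\Cs$ and $y_3>-\kappa/L$.

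Properties (iii) and (iv) hold by construction. A $\sigma$-ball of small absolute radius is covered by at most $L$ sets on which $\phi_0$ is an $L$-quasisimilarity that extends to $\R^3$. This gives (ii). The same remains true in a cyclic cover of order at most $L$ branched along a normal line, since such a cover is a winding map and can be cut into sectors.

\emph{Step 5: filling.} Let $\varphi$ be a function on $\R^2$, smooth off $\Cs$, of finite type and comparable to $\dist(\cdot,\Cs)$. Put $G=\{y_3<-\varepsilon\varphi(y_1,y_2)\}\subset U$. Take $\varepsilon$ so small that $G$ contains the images of the inner boundary of the collar and of the sides of the ropes and tubes. By Sard's theorem we may suppose that $\partial G$ is transverse to the images of the edges.

Keep $\phi_0$ where its value is not in $G$, and let $W$ be the closure in $\Omega$ of the rest of $\Omega$. Then $W$ is a $3$-manifold, and $\phi_0\colon\partial W\to\partial G$ is a branched cover of finite degree off $\Cs$. Lifting paths in $G$ towards $\bar x$ shows that $W$ is connected, and is so within a bounded range of each node. Lifting paths outside $G$ towards $x$ shows that the kept part of the collar is connected to $\Sigma$.

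Consider the main nodes $v$ whose generations lie in a sparse arithmetic progression with a large first term. Over the first such balls $2Q_v$, keep the finitely many uncut M\"obius copies whole, removing them from $W$. On $\partial W$, the conditions $\phi_0(x)\in2Q_v$ and $x\in2Q_v$ are then equivalent, except within a bounded range of $v$. So the curves in $\partial W$ over $\partial(2Q_v)$ bound a compact separating surface $S_v\subset W$ in this range. Adding handles between its components, we make $S_v$ connected. The $S_v$ are disjoint, because the progression is sparse.

Extend $\phi_0$ to a branched cover of $S_v$ onto the disc $\overline G\cap\partial(2Q_v)$. This is possible by the Hurwitz existence theorem for simple covers. The surfaces cut $W$ into compact connected pieces. The boundary of each piece covers, with degree at least $3$, the boundary of a topological ball in $\overline G$. This boundary is connected. For the piece below $S_v$, the reason is that every boundary component covers the whole target sphere, and so meets $S_v$. For the top piece, the reason is that its complement in $\Sph^3$ is connected. So Theorem~\ref{thm:BE} extends the map over each piece.

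Pull back the Lipschitz structure of the target. On the kept part it agrees with the usual one. By Theorem~\ref{thm:TV}, applied first near the surfaces $S_v$ and then on the pieces, we can reparametrise the domain so that the map becomes locally quasiregular. The reparametrisation has finite type and fixes a neighbourhood of $\phi_0^{-1}(\overline H\setminus\Cs)$. Call the result $\phi$, and extend it by the identity outside $\Omega$. By finite type its dilatation is bounded, and it is continuous at $\Cs$. Since $\Cs$ has finite length, it is removable. Property (i) is clear. We keep the metric $\sigma$ on all of $S$, including the part where the map has been changed.
\end{proof}

\section{Expansion and branch values}\label{sec:branch}

Near $\Sigma$ the map $\phi$ is close to the identity, so it does not expand. We remedy this by crumpling the image of $\Sigma$, in the manner of the snowflake embeddings of \cite{Bi,DT}.

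\begin{lemma}\label{lem:snow}
There is an $L$-quasiconformal homeomorphism $\chi$, supported in $E(1/m)$ and moving points by at most $L/m$, whose singular values in the metric $d$ lie between $1/L$ and $4^mL$. They are comparable to $4^m$ on $E(m^{-2m})$, and $\chi$ is an $L$-quasisimilarity on each ball of radius $m^{-2m}$.
\end{lemma}

\begin{proof}
Choose a diffeomorphism $\omega$ of the strip $[0,1]\times\R$ that is the identity for $|t|\ge1$ and satisfies $D\omega(x,0)\in SO(2)\diag(4,2)$. Extend it to the plane by reflection. Let $\omega_1$ be $\omega$ acting on $(x_1,t)$, and put $P=\diag(4,1,2)$. Let $\omega_2=P^{-1}\circ\omega'\circ P$, where $\omega'$ is $\omega$ acting on $(x_2,t)$. On $\{t=0\}$ we have $D\omega_1\in SO(3)P$ and $D\omega_2\in4P^{-1}SO(3)$.

Let $\chi_i(x)=m^{-i}\omega_k(m^ix)$, where $k\equiv i\pmod2$, and put $\chi=\chi_1\circ\dots\circ\chi_{2m}$. If $m^{-i-1}\le|t|\le m^{-i}$, the factors beyond $\chi_i$ act trivially. The derivative of each factor before $\chi_i$ is within $O(1/m)$ of a value that it takes on the plane. As there are $2m$ factors, the singular values of $D\chi$ are comparable to $2^i$. For $|t|\le m^{-2m}$ they are comparable to $4^m$.

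The map $\chi$ preserves $[0,1]^2\times\R$ and each of its faces. A barycentric subdivision of $\Sigma$ folds onto a triangle, which we identify with $[0,1]^2$ by a PL map. Lift $\chi$ through this folding.
\end{proof}

Put $g_0=R\circ\chi\circ\phi$. Let $x\in S$ and $y=\phi(x)\in H$. By \eqref{eq:kappa} we have $\kappa\ge\delta\hgt(y)/L$, and if $\kappa\le4^m\delta\hgt(y)$ then $y\in E(m^{-2m})$. Hence
\begin{equation}\label{eq:expand}
g_0^*d\ge\frac1L\max\Big\{4^m\delta,\ \frac{\kappa}{\hgt(y)}\Big\}\,\sigma,\qquad
\dist_\sigma(x,Z)\ge\frac1L\min\Big\{1,\ \frac{\hgt(y)}{\kappa}\Big\}.
\end{equation}

\begin{proposition}\label{prop:gates}
There are a quasiregular map $g$, a constant $L_1=L_1(b,s)$, and a $100r_*$-separated family of normal lines, such that:
\begin{enumerate}
\item $g=g_0$ outside $E(3r_*)\cap g_0^{-1}(H)$, and locally on that set $g=\omega\circ g_0$, where $\omega$ is $L_1$-bi-Lipschitz and moves points by at most $r$ in the metric $d$;
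\item for every $n$, the branch values of $g^n$ in $E(r_*)$ lie on these lines, and the local indices over them are at most $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, distances refer to $d$, and constants may depend on $b$ and $s$ but not on $m$ or $\beta$.

\emph{Step 1: free balls.} Call a point \emph{free} if its $g_0$-orbit never meets $E(4r_*)$, and \emph{$\lambda$-free} if its whole $\lambda$-neighbourhood is free. There is $c>0$ such that every ball of radius $\lambda\in[r_*/c,\,4^mr]$ contains a free ball of radius $c\lambda$.

Indeed, follow the ball until it comes within $1/4$ of $\Omega$. As $\Sigma$ is smooth, a comparable sub-ball misses $E(4r_*)$. If this sub-ball lies in $\Omega$, it is mapped into $U$. Otherwise apply $g_0$ and repeat. By Lemma~\ref{lem:visits} this stops after at most $N+1$ steps. All the radii involved are less than $m^{-2m}$, so the maps are quasisimilarities by Lemma~\ref{lem:snow}.

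\emph{Step 2: gates.} Take a maximal $200r_*$-separated subset of $\Sigma$. Over each of its points, take a ball of radius $r_*/4$ in $E(3r_*)\setminus(E(2r_*)\cup\Omega)$. The map $g_0$ expands this ball by about $4^m$. By Step~1 and the density of the normal lines, some normal line meets the ball at a point whose image is $r$-free. The segment of that line from this point to depth $r_*$ inside $\Omega$ is a \emph{gate}. Let $E^*$ be the union of $E(r_*)$ and the flat-ended cylinders of radius $\delta$ about the gates.

We modify $g_0$ only in $E^*$, so as to achieve the following.
\begin{itemize}
\item[($*$)] If $x$ lies on a gate or on an edge of a cell, then the first return of $x$ to $E^*$, if there is one, lies on a gate.
\end{itemize}
This implies (ii). For the branch points with image in $H$ lie on edges, and the gates avoid the edges. So an orbit in $H$ passes through at most one branch point, and all its later visits to $E^*$ are on gates.

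\emph{Step 3: moving an arc.} A \emph{$K$-strand} is a map $\xi$ from a neighbourhood of a segment $J\subset\R^3$ to $\Sph^3$, with two properties:
\begin{itemize}
\item each $x\in J\cap\xi^{-1}(H)$ is the centre of a ball $B_x$ that $\xi$ maps by a $K$-quasisimilarity onto a set of diameter $r/K$;
\item each end of $J$ is mapped into $\overline U$ or to an $r/K$-free point.
\end{itemize}
A \emph{move} precomposes $\xi$ with a bi-Lipschitz homeomorphism supported in the balls $\varepsilon B_x$ for which $\xi(x)$ is not $r/2K$-free. Here $\varepsilon=\varepsilon(K)$ is as small as we please. The support lies in a thin double cone about $J$. We perform the following round of moves, with constants depending only on $K$.

First, cut the part of $J$ that is not yet free into segments whose images have diameter comparable to $\varepsilon r$. Using Step~1, move each cut point to the centre of a free ball of comparable size. Each segment $J'$ is a diameter of a ball, its \emph{bead}, and the beads are disjoint.

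Next fix a bead, and let $k\ge0$ be least such that its image under $R^k\circ\xi$ comes within $1/4$ of $\Omega$. By Theorems~\ref{thm:def} and~\ref{thm:smooth} and the compactness of normalised quasisimilarities, a $C^0$-small move makes $\xi$ smooth, with uniform bounds, on a slightly smaller concentric ball. We take this ball so large that the rest of $J'$ stays well inside the free balls. By Sard's theorem, a small translation makes $R^k\xi(J')$ cross $\Sigma$ at boundedly many points, with a definite angle. Near each crossing, straighten the curve and slide it onto the line of a gate. This is possible because the gates are $Lr_*$-dense and $r_*/r=1/m$. Now $R^k\xi(J')$ meets $E^*$ only in whole gates. It follows their lines for a length comparable to $r$, and elsewhere it stays at distance comparable to $r$ from $\Sigma$.

The parts of this curve in $\Omega\setminus E^*$ are mapped into $U$. Each part outside $\Omega\cup E^*$ gives a $K'$-strand for the map $R\circ\chi\circ R^k\circ\xi$, because its ends are cut points or outer ends of gates. The moves of these new strands have disjoint supports inside the bead, and $R^k\circ\xi$ maps these supports outside $\Omega\cup E^*$. Near the end of a gate, this holds because $\chi$ expands by about $4^m$ and $r/4^m=o(\delta)$. So later moves do not disturb what has been achieved.

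Repeat with the new strands. By Lemma~\ref{lem:visits}, none is left after $N+1$ rounds. Hence a move with a bounded bi-Lipschitz constant ensures that, for every point of $\xi(J)$, the first visit to $E^*$, if any, is on a gate.

\emph{Step 4: modifying the map.} A homeomorphism supported in a set $A\subset H$ may be post-composed with $g_0$ on a single component of $g_0^{-1}(A)$. If $A$ has diameter at most $r$ and the component meets an edge or a gate, then by \eqref{eq:expand} the component has diameter $o(\delta)$. In this way, first move the image of each vertex, if it lies in $H$, to a $cr$-free point.

Each edge is now a strand, for the quasisimilarity extending $\phi$ from an adjacent cell followed by the remaining factors of the map. Each gate is a strand for $g_0$. If $\psi$ is the move given by Step~3, post-compose with $\xi\circ\psi\circ\xi^{-1}$ on the components that meet the edge or gate. As the supports lie in thin double cones, these components are disjoint for different strands. This gives ($*$) and (i).
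\end{proof}

Enlarging $L_1$, we may assume that $g^*d\ge d/L_1$ and $K(e,g^*e)\le L_1$ on the part of $g^{-1}(H)$ outside the stretched tubes, and that $K(\sigma,g^*e)\le L_1$ on $S\cap g^{-1}(H)$.

\section{Removing the distortion}\label{sec:uqr}

\begin{proposition}\label{prop:unif}
There are quasiconformal homeomorphisms $h_0=\id,h_1,h_2,\dots$ of $\Sph^3$ such that:
\begin{enumerate}
\item the maps $g^n\circ h_n^{-1}$ have uniformly bounded dilatation;
\item $h_{n+1}=h_n$ on $g^{-n}(\overline U)$;
\item $h_{n+1}\circ h_n^{-1}\to\id$ uniformly.
\end{enumerate}
\end{proposition}

Without the stretched tubes, it would be enough to apply Proposition~\ref{prop:thin} along $g^{-n}(\Sigma)$ at each time $n$. The stretch is too large to be corrected in this way. Instead we record it in an auxiliary conformal structure, and cancel it only at points whose orbit is about to meet $I$. We first show that these points lie in well separated balls.

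Put $X_n=g^{-n}(H)$, with the pulled-back metric $d_n$ and the structure $\mu_n=(g^n)^*e$. Put $S_n=g^{-n}(S)$ and $Z_n=g^{-n}(Z)$, with the pulled-back metric $\sigma_n$. By Proposition~\ref{prop:gates}(ii), over a ball of radius $r_*$ centred on $\Sigma$, the map $g^n$ is a disjoint union of cyclic covers of order at most $L$, branched along a single normal line. Therefore $(X_n,g^{-n}(\Sigma))$ is regular at scale $r_*/L$, and $(S_n,Z_n)$ is regular at an absolute scale. Ropes and tubes lift homeomorphically.

\subsection*{Marked points}
For a node $v$ of generation $j>j_0$, let the \emph{patch} $O_v$ be the part of $E\cap\Omega$ in $R^{-t_v^-}(\frac32Q_v)$. It lies along the floor of the shield of the parent of $v$, at height about $\eta\ell_j$. Call $y\in H$ \emph{marked} if the first visit of its $g$-orbit to $\Omega$, possibly at time $0$, is in $I$ or in a patch.

\begin{lemma}\label{lem:blobs}
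For each $n$ there is a family of embeddings $\zeta\colon B_3\to S_n$, called \emph{blobs}, each with a \emph{size} $\lambda\le C$, such that the following holds for a constant $C=C(b)$:
\begin{enumerate}
\item $\zeta$ is $C$-bi-Lipschitz for $\sigma_n/\lambda$, and $\zeta(B_3)$ meets $Z_n$ and has diameter at most $\lambda$;
\item if two blobs meet, the ratio of the larger size to the smaller is at least $b^{s/2}/C$;
\item if $x\in S_n$ and $g^{n+1}(x)$ is marked, then $x$ lies in some $\zeta(B_1)$, or $g^n(x)$ lies in a patch.
\end{enumerate}
A blob either lies over a rope or has size at most $L/\sqrt q$.
\end{lemma}

\begin{proof}
Let $Y$ be a zone of generation $j$, with centre $p$. By Lemma~\ref{lem:zones}(i) and \eqref{eq:kappa}, we have $\kappa\ge\sqrt q\,\ell_j/L$ on $\phi_0^{-1}(Y)$, except at points whose base point lies on the floor of $D_v$ within $\sqrt q\,\ell_j$ of $p$. This exception occurs only if $t=t_v$.

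Consider first the non-exceptional points. In each $\sigma_n$-ball of a small absolute radius, the preimage of $Y$ under $\phi_0\circ g^n$ is covered by $L$ balls of radius $L\ell_j/\kappa$. Merge any two of these whose large multiples meet, and repeat. For large $q$ each cluster has at most $L$ members. This gives disjoint blobs of size comparable to $\ell_j/\kappa$, whose images lie within $L\ell_j$ of $p$.

For each exceptional rope, with base point $a$, take one blob in each lift of the rope. Let $\zeta(B_1)$ contain the part over $\overline H\cap\{L_0\hgt(a)\le|y-a|\le2\sqrt q\,\ell_j\}$, and let $\zeta(B_3)$ be the interior of a slightly longer segment of the rope. Here $L_0$ is an absolute constant, so large that every remaining exceptional point $x$ satisfies $|\phi_0(x)-x|\le2L_0\hgt(x)$. We now fix $\eta=1/(10L_0)$.

In all cases the size of a blob is $\ell_j/\kappa$, up to a factor depending on $b$, and its image lies within $L\sqrt q\,\ell_j$ of $p$. Blobs of the same zone are disjoint. If blobs of different zones meet, the generations differ by more than $s/2$, by Lemma~\ref{lem:zones}(ii). This proves (i) and (ii).

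For (iii), put $x'=g^n(x)$. By Lemma~\ref{lem:visits}, the orbit of $g(x')$ follows the $R$-orbit of $\phi(x')$ to within $O(1/m)$ until it meets $\Omega$. There are two cases.

Suppose that it meets $\Omega$ at $z=g^t(x')\in I\cap\Omega_w$. By \eqref{eq:shield} we have $t\le t_w$, since otherwise the orbit would have entered $D_w$ earlier. So $w$ or one of its ancestors, $v$ say, satisfies $t_v^-<t\le t_v$. The point $\phi(x')$ is within $O(1/m)$ of $R^{-t}(z)$, so it lies in the zone $R^{-t}(2Q_v)$.

Suppose instead that the orbit meets $\Omega$ at $g^k(x')\in O_v$. Put $t=k+t_v^-$ and $z=R^{t_v^-}(g^k(x'))$. As $\eta\ell_j>3\ell_{j+1}$, \eqref{eq:shield} again gives $t\le t_v$, and $\phi(x')\in R^{-t}(2Q_v)$.

In both cases, if $x$ is in no $\zeta(B_1)$, then $x'$ is a remaining exceptional point. So $t=t_v$, the point $x'$ lies along the floor of $D_v$, and $|\phi(x')-x'|\le\ell_{j+1}/2$. Hence $\hgt(z)<\ell_{j+1}$. This is possible only in the first case, with $w\ne v$. So $z\in Q_{v'}$ for a child $v'$ of $v$, and $x'\in O_{v'}$.
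\end{proof}

All the conditions on $b$ have now been stated. They involve only absolute constants, and we fix $b$.

\subsection*{Squeezing}
Let $L_2$ be a large absolute constant, fixed below. We consider pairs $(h,\nu)$, where $h$ is a quasiconformal homeomorphism of $\Sph^3$ and $\nu$ is a conformal structure. An open set $Q$ is:
\begin{itemize}
\item \emph{plain} if $\nu=h^*e$ on $Q$;
\item a \emph{frame} if there are an embedding $\tau\colon Q\to\R^3$ and $a\in[1,a_*]$ with $K(\nu,\tau^*e)\le L_2$ and $K(h^*e,(A_a\circ\tau)^*e)\le L_2$;
\item \emph{tame} if there are an embedding $\tau\colon Q\to\R^3$ with $K(\nu,\tau^*e)\le L_2$, and a union $P$ of at most $20$ planes, such that each component of $Q\setminus\tau^{-1}(P)$ is a frame.
\end{itemize}
These properties pass to open subsets. They are transported when we \emph{pull back} the pair to $(h\circ\psi,\psi^*\nu)$. On a tame set, $\nu$ is $L_2$-standard and
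\begin{equation}\label{eq:tame}
K(\nu,h^*e)\le L_2^2a_*.
\end{equation}
The constants in the next lemma do not depend on $a_*$. This is what allows tubes of uncontrolled length.

\begin{lemma}\label{lem:squeeze}
For each $K$ there are $G(K)\ge K$ and $c(K)>0$ with the following property. Let $\zeta$ be a blob of size $\lambda$ whose image is tame and satisfies $K(\sigma_n,\nu)\le K$. Then we can precompose $h$ with a homeomorphism supported in $\zeta(B_2)$, and change $\nu$ there, so that:
\begin{itemize}
\item $\zeta(B_{3/2})$ is plain;
\item $K(\sigma_n,\nu)\le G(K)$ on $\zeta(B_3)$;
\item every open subset of $\zeta(B_3)$ of diameter at most $c(K)\lambda$ is tame.
\end{itemize}
\end{lemma}

\begin{proof}
Put $u=(1-|y_1|-|y_2|)_+$, and define
\[
\psi_a(y)=\Big(y_1,\ y_2,\ y_3-\big(1-\tfrac1a\big)\operatorname{sgn}(y_3)\min\big\{|y_3|,\tfrac12(3u-|y_3|)_+\big\}\Big).
\]
This homeomorphism is supported in the octahedron $O=\{|y_3|<3u\}$, and is affine off $19$ planes. On $O'=\{|y_3|<u\}$ it equals $A_a^{-1}$. Elsewhere its dilatation is at most $10$, whatever $a\ge1$ is.

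By quasisymmetry, $B_1$ contains a ball $B'$, of radius bounded below in terms of $K$, such that $Q=\zeta(B')$ avoids the planes. So $Q$ is a frame, with data $\tau$ and $a$. Translate and dilate $\tau$ so that $O\subset\tau\zeta(\frac12B')$ and $O'\supset\tau\zeta(B'')$, where $B''$ is another ball of radius bounded below. Replace $h$ by
\[
h'=h\circ\tau^{-1}\circ\psi_a\circ\tau.
\]
Then $K((h')^*e,(A_a\circ\psi_a\circ\tau)^*e)\le L_2$ on $Q$. Replace $\nu$ by $(h')^*e$ on $\tau^{-1}(O')$, and by $\tau^*e$ on $\tau^{-1}(O\setminus O')$.

We still have $K(\nu,\tau^*e)\le L_2$ on $Q$, so $\nu$ has changed by at most $L_2^2$. The set $\tau^{-1}(O')$ is plain, and is a frame with data $\tau$ and $1$. Each affine piece of $O\setminus O'$ gives a frame with data $\psi_a\circ\tau$ and $a$. Hence $Q$ is tame, with the same constant $L_2$. A small enough set either lies in $Q$ or avoids $\tau^{-1}(O)$, so it is tame. Finally, pull the pair back by a diffeomorphism of $B_2$, transported by $\zeta$, that has compact support and controlled distortion and maps $B_{3/2}$ into $B''$.
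\end{proof}

Write $\Phi(K)=\Phi(K,L_2)$. The next lemma squeezes all the blobs, although they are nested to any depth.

\begin{lemma}\label{lem:descent}
Let $K_1\ge K_0(L_2)$ be an absolute constant. There are $K_3$ and $c>0$, depending only on $b$, such that the following holds if $s$ is large. Suppose that $K(\sigma_n,\nu)\le K_1$ on $S_n$, and that all blobs and all $\sigma_n$-balls of radius $1/L$ are tame. Then we can modify $(h,\nu)$ within bounded $\sigma_n$-distance of $Z_n$, precomposing $h$ with a homeomorphism of bounded $\sigma_n$-displacement, so that:
\begin{itemize}
\item $K(\sigma_n,\nu)\le K_3$ on $S_n$;
\item the ball of radius $c\min\{1,\dist(x,Z_n)\}$ about each $x\in S_n$ is tame;
\item $\zeta(B_{5/4})$ is plain for every blob $\zeta$.
\end{itemize}
A point whose neighbourhood of radius $1/c$ was plain keeps a plain neighbourhood of radius~$1$.
\end{lemma}

\begin{proof}
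Put $K'=\Phi^2(K_1)$, $K_2=\Phi^2(G(K'))$ and $K_3=\Phi(K_2)$, where $\Phi^2=\Phi\circ\Phi$. Let $\rho$ be small compared with $1/C(b)$, with $c(K')$, and with the constant $\rho(K_2,L_2)$ of Proposition~\ref{prop:thin}. Put $\lambda_k=C(b)\rho^k$. Choose $s$ so that $b^{s/2}/C(b)>\rho^{-4}$.

In round $k\ge0$, we first apply Lemma~\ref{lem:squeeze} to each blob with size in $(\lambda_{k+1},\lambda_k]$ whose image is not already plain. We then pull back by the map of Proposition~\ref{prop:thin}, applied along $Z_n$ at scale $\lambda_{k+2}$. We claim that after round $k$:
\begin{enumerate}
\item[(a)] $K(\sigma_n,\nu)\le K_1$ on $N_{10\lambda_{k+3}}(Z_n)$;
\item[(b)] all balls of radius $5\lambda_{k+2}$ are tame.
\end{enumerate}
Assume this for the earlier rounds. For the first rounds the hypotheses of the lemma take their place.

By Lemma~\ref{lem:blobs}(ii), the blobs of rounds $k-2$, $k-1$ and $k$ are pairwise disjoint. The gap between $\zeta(B_2)$ and the boundary of a blob is much wider than the scales of all the corrections that follow its squeeze. So a blob of round $k$ has not been influenced by the squeezes of the two preceding rounds. It lies in $N_{\lambda_k}(Z_n)$. By (a) for round $k-3$ and the locality in Proposition~\ref{prop:thin}, we have $K(\sigma_n,\nu)\le K'$ on it. By (b) for round $k-2$ it is tame. So Lemma~\ref{lem:squeeze} applies.

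After these squeezes, $K(\sigma_n,\nu)\le K_2$ on $N_{\lambda_k}(Z_n)$, and balls of radius $10\lambda_{k+2}$ are tame. So Proposition~\ref{prop:thin} applies, and gives (a) and (b).

No operation creates values above $K_3$. The displacements are summable, and by \eqref{eq:tame} the successive maps $h$ are uniformly quasiconformal, so they converge to a quasiconformal map. A point at distance $\lambda$ from $Z_n$ has a neighbourhood of radius $\lambda/2$ that is untouched once $\lambda_k<\lambda/2$. With (b), this gives the tameness asserted.

An operation supported in a plain set leaves it plain. So a plain set is eroded only by the diameters of the later operations that meet its boundary. These have bounded sum. For $\zeta(B_{3/2})$ their sum is $O(\rho)$ times the size of $\zeta$. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unif}]
We first fix the constants. On a plain subset of $X_n$, the structure $\nu$ is $L$-standard, because $h$ will preserve $H$. Take $L_2$ to be a large absolute multiple of the corresponding constant $K_0(L)$, and $K_1$ a large absolute multiple of $K_0(L_2)$. Lemma~\ref{lem:descent} gives $K_3$ and $s$, and hence $N$ and $L_1$. For $0\le i\le N$, put
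\[
M_0=L_1K_3,\qquad M_{i+1}=L_1\Phi(M_i),\qquad r_i=(2L_1)^{-i}r.
\]
None of the $M_i$ depends on $m$, which we now take large.

For $x\in X_n$, let $i(x,n)$ be the number of times $k<n$, later than the last visit to $\Omega$ before time $n$, at which $d(g^k(x),\Omega)\le1/2$. By Lemma~\ref{lem:visits}, $i(x,n)\le N$. We construct pairs $(h_n,\nu_n)$ with the following property.
\begin{itemize}
\item[$(\mathrm P_n)$] For $x\in X_n$ and $i=i(x,n)$, the $d_n$-ball of radius $r_i$ about $x$ is tame, and $K(\mu_n,\nu_n)\le M_i$ on it. If $g^n(x)$ is marked, this ball is plain.
\end{itemize}
The pair $(\id,e)$ satisfies $(\mathrm P_0)$. Suppose that $(\mathrm P_n)$ holds.

\emph{Step 1: the wall.} Pull back by the map of Proposition~\ref{prop:thin}, applied along $g^{-n}(\Sigma)$ at scale $r_*/L$. Since $r_*=o(r_N)$, the ball of radius $r_i/2$ about $x$ stays tame, and stays plain if it was so. On it we have $K(\mu_n,\nu)\le\Phi(M_i)$. Since $m^2\delta=o(r_*)$, we also have $K(\mu_n,\nu)\le K_0(L_2)$ on $g^{-n}(E)$. Points of $I$ are marked. So on $g^{-n}(I)$ the locality of the estimates gives the better bound
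\begin{equation}\label{eq:onI}
K(\mu_n,h^*e)\le K_0(L).
\end{equation}

\emph{Step 2: the tubes.} On each lift of a stretched tube, replace $\nu$ by $\tau^*e$, where $\tau$ is the lifted chart of Proposition~\ref{prop:model}(iv). By \eqref{eq:onI} and the choice of $L_2$, the middle third of the tube is a frame with stretch $a$, and the other two thirds are frames with stretch $1$. So the whole tube is tame.

Now $K(\sigma_n,\nu)\le K_1$ on $S_n$. A blob or a small $\sigma_n$-ball either lies in such a tube, or avoids the stretched tubes and has $d_n$-diameter $O(\delta)$. In both cases it is tame.

\emph{Step 3: the blobs.} Apply Lemma~\ref{lem:descent}, and call the result $(h_{n+1},\nu_{n+1})$. All the changes were made in $X_n$, which gives (ii).

\emph{Step 4: proof of $(\mathrm P_{n+1})$.} Let $x\in X_{n+1}$ and $y=g^n(x)$. There are three cases.
\begin{itemize}
\item If $d(y,\Omega)>1/2$, nothing has changed near $x$, and $g=R$ near $y$.
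\item Suppose that $0<d(y,\Omega)\le1/2$. The $d_{n+1}$-ball of radius $r_{i+1}$ lies in the $d_n$-ball of radius $r_i/2$. By \eqref{eq:expand}, it enters $g^{-n}(\Omega)$ to a depth of only $o(\delta)$, so Steps 2 and 3 do not affect it. On it, $K(\mu_{n+1},\mu_n)\le L_1$. Also $g(y)$ is marked exactly when $y$ is. So Step~1 gives the claim.
\item Suppose that $y\in\Omega$, so that $i(x,n+1)=0$. By \eqref{eq:expand}, the $d_{n+1}$-ball of radius $r$ has $\sigma_n$-radius $o(1)\min\{1,\dist(x,Z_n)\}$. Here we continue $\sigma$ across $\Sigma$ by $d/\delta$. By Lemma~\ref{lem:descent}, or by Step~1 near $\Sigma$, the ball is tame and satisfies $K(\mu_{n+1},\nu_{n+1})\le M_0$. If $g(y)$ is marked, apply Lemma~\ref{lem:blobs}(iii). Either the ball lies in some $\zeta(B_{5/4})$, which is plain, or $y$ lies in a patch. In the second case $y$ is itself marked and lies far from $I$. So its $d_n$-ball of radius $r_N/2$ was plain before Step~3, and the last assertion of Lemma~\ref{lem:descent} applies.
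\end{itemize}

\emph{Step 5: proof of \textup{(i)}.} By $(\mathrm P_n)$ and \eqref{eq:tame}, $K(\mu_n,h_n^*e)\le M_NL_2^2a_*$ on $X_n$. On $X_n\setminus X_{n+1}$, the bounds in Steps 1--3, together with \eqref{eq:tame} and the finite dilatation of $g$, bound $K(\mu_{n+1},h_{n+1}^*e)$ independently of $n$. This set is mapped into $\overline U$ by $g^{n+1}$, and $g$ is an isometry there. So neither structure changes on it afterwards.

\emph{Step 6: proof of \textup{(iii)}.} Let $\varepsilon_n$ be the supremum of the diameters of the sets $h_{n+1}(B)$, over $d_n$-balls $B$ of radius $r_*/L$ centred on $g^{-n}(\Sigma)$. The map $h_n^{-1}\circ h_{n+1}$ moves each point along a chain of such balls, whose length is bounded independently of $n$. So it suffices to show that $\varepsilon_n\to0$.

Each $B$ contains a ball of comparable radius that lies over $\Omega\setminus E$, and hence in $X_n\setminus X_{n+1}$. In the regular charts, $h_{n+1}$ is uniformly quasiconformal with values in $H$. By quasisymmetry, $h_{n+1}(X_n\setminus X_{n+1})$ has volume at least a constant times $\varepsilon_n^3$. By (ii), these sets are pairwise disjoint. Hence $\sum\varepsilon_n^3<\infty$.
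\end{proof}

\section{The map and its dynamics}\label{sec:dyn}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $f_n=h_n\circ g\circ h_{n+1}^{-1}$ and $G_n=g^n\circ h_n^{-1}$. Let $K$ bound the dilatations of the $G_n$. Since
\[
G_n\circ(f_n\circ f_{n+1}\circ\dots\circ f_{n+k-1})=G_{n+k},
\]
each composition $f_n\circ\dots\circ f_{n+k-1}$ has dilatation at most $K^2$.

Let $O=h_1(g^{-1}(U))$. By Proposition~\ref{prop:unif}(ii), we have $f_n^{-1}(U)=O$, and $f_n=g\circ h_1^{-1}$ on $O$, for every $n$. So the $f_n$ all agree on $O$, and outside a compact subset of $O$ they omit a fixed ball. Hence they form a normal family \cite{Ri}. Let $f$ be the uniform limit of a subsequence $f_{n_j}$.

By Proposition~\ref{prop:unif}(iii), $f_{n_j+i}\to f$ for each fixed $i$. So $f^k$ is the uniform limit of the maps $f_{n_j}\circ\dots\circ f_{n_j+k-1}$. It is therefore quasiregular, with dilatation bounded in terms of $K$ alone.

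We have $f=R$ on $\overline U$, and $f=g\circ h_1^{-1}$ on $O$. Let $x\in\Cs$. Points of $h_1(\Omega\setminus E)\subset H$ accumulate at $x$, and their images lie in $U$, near $R(x)$. These images also have preimages in $U$ near $x$. So $x$ is a branch point of $f$. In particular $f$ is not injective, and it is uqr.

The iterates of $f$ are isometries on $U$. So $U$ lies in an invariant Fatou component $U'$, on which they have a non-constant limit. By \cite[proof of Proposition~4.9]{HMM}, see also \cite[Theorem~2.3]{FM2}, $f$ is injective on $U'$. Hence $\Cs\cap U'=\emptyset$, and so $\Cs\subset\J(f)$. Now $\Cs$ meets every invariant circle in $\partial U$, and $R$ is minimal on each of these circles. As $\J(f)$ is closed and invariant, $\partial U\subset\J(f)$. Thus $U'=U$. It is a rotation domain, and it contains the circle $\{w=0\}$ of fixed points.
\end{proof}

\begin{remark}
Several steps use compactness, so the proof gives no explicit bound on the degree or the dilatation of $f$. Dimension three is used in Theorems~\ref{thm:smooth} and~\ref{thm:BE}, and in the choice of normal lines disjoint from the branch set. We do not know whether Siegel domains exist for $n\ge4$, or for $n=3$ when $\alpha$ is not of bounded type.
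\end{remark}

\end{document}
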